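\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tE}{\widetilde{E}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{Smoothly knotted surfaces with cyclic knot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every unknotted non-orientable surface in $S^4$ with non-zero normal Euler number has infinitely many exotic copies. We also prove that for every $g \ge 1$, some homotopy $4$-sphere contains infinitely many smoothly knotted orientable surfaces of genus $g$ with knot group $\Z$. For $g \ge 3$ these are topologically unknotted. Both results come from Real structures on $4$-manifolds built out of a nodal curve in a bielliptic surface. The complement of the fixed set is a weak symplectic filling, and this property survives connected sums.
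\end{abstract}

\maketitle

\section{Introduction}

Let $S \subset S^4$ be a closed, connected, smoothly embedded surface. Its {\em knot group} is $\pi_1(S^4 \setminus S)$. We call $S$ {\em unknotted} if it bounds a handlebody or is a connected sum of standard projective planes. Unknotted surfaces have cyclic knot group, and the {\em smooth unknotting problem} asks whether the converse holds. This is also a question about involutions. The double cover $X$ of $S^4$ branched along $S$ carries an orientation preserving involution with fixed set $S$, a {\em Real structure} in the language of \cite{bar}, and the problem has been a main motivation for Real Seiberg--Witten theory \cite{mi,bar3}.

Suppose first that $S$ is non-orientable of genus $h$. Its normal Euler number $e$ belongs to $\{-2h, -2h+4, \dots, 2h\}$ \cite{mas}, and each such value is attained by one unknotted surface $U_{h,e}$. We say that two surfaces are {\em equivalent} if a diffeomorphism of the ambient manifold takes one to the other. Our first result answers the smooth unknotting problem whenever $e \neq 0$.

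\begin{theorem}\label{thm:nonor}
Let $h \ge 1$ and let $e \in \{-2h, -2h+4, \dots, 2h\}$ be non-zero. Then $S^4$ contains infinitely many pairwise inequivalent smooth surfaces which are topologically isotopic to $U_{h,e}$.
\end{theorem}

The first exotic surfaces in $S^4$ were found by Finashin--Kreck--Viro \cite{fkv} and have $(h,|e|) = (10,16)$. Finashin \cite{fin} reached $(6,8)$ and Mati\'c--\"Ozt\"urk--Reyes--Stipsicz--Urz\'ua \cite{morsu} reached $(5,6)$. Miyazawa \cite{mi} used Real Seiberg--Witten theory to construct exotic projective planes, and Baraglia \cite{bar3} extended his construction. The case $h=1$ of Theorem \ref{thm:nonor} is Miyazawa's theorem, and we prove the cases $h \ge 2$. As far as we know, all earlier exotic copies of $U_{h,e}$ have $|e| \ge 2h-4$, that is, $\min(b_+(X), b_-(X)) \le 1$. Theorem \ref{thm:nonor} asks only that $b_+(X) \neq b_-(X)$. Thus for all $a \neq b$, complex conjugation on $\# a \mathbb{CP}^2 \# b \overline{\mathbb{CP}^2}$ has infinitely many equivariant smoothings whose quotient is the standard $S^4$.

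For orientable surfaces we are not aware of any counterexample in the literature (see \cite{cg} for a recent discussion). We obtain counterexamples of every positive genus in homotopy spheres.

\begin{theorem}\label{thm:or}
There is a smooth homotopy $4$-sphere $W$ with the following property. For every $g \ge 1$, the homotopy sphere $\# g W$ contains infinitely many pairwise inequivalent orientable surfaces of genus $g$ with knot group $\Z$, none of which bounds a smoothly embedded handlebody. If $g \ge 3$, they are all topologically unknotted.
\end{theorem}

We have not been able to decide whether $W$ is diffeomorphic to $S^4$. If it is, then the smooth unknotting conjecture fails in $S^4$ in every positive genus. As it stands, our results leave open the orientable case and the case $e=0$ in the standard sphere.

The earlier examples are detected by invariants of the closed manifold $X$. We work instead with the complement of the fixed set, in which the rim tori are homologically essential. We call $S$ {\em fillable} if this complement is a weak symplectic filling with a suitable Legendrian meridian (Definition \ref{def:fill}). Like the non-vanishing of the integer Real Seiberg--Witten invariant, which is exploited in \cite{bar}, fillability is preserved by equivariant connected sums. A standard projective plane is fillable, whereas the unknotted torus is not. Both theorems therefore come down to finding a replacement for the unknotted torus.

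\begin{theorem}\label{thm:tori}
\leavevmode
\begin{itemize}
\item[(1)]{There is a fillable torus in $S^4$ whose double branched cover is simply-connected.}
\item[(2)]{There is a fillable torus with knot group $\Z$ in a homotopy $4$-sphere.}
\end{itemize}
\end{theorem}

Both tori are obtained by folding up the boundary of a single $4$-manifold $Z$. Several of the ideas involved have earlier sources. Folding a boundary by an orientation reversing involution is used in \cite{llp,lp}. The curve from which we build $Z$ is a translate of a configuration studied by Hirzebruch \cite{hir} and Di Cerbo--Stover \cite{ds}, and our gluing along corners is a variant of the sums in \cite{ms}. Baykur showed that the simplest signature zero models remain aspherical under torus surgery \cite{fake}, and overcame this with a gluing boundary on which a commutator dies \cite{small}. Commuting meridians play that role here. To pass from one surface to infinitely many we use knot surgery on rim tori, following \cite{fs1,fs2}, and count factors of the resulting invariant, as in \cite{jmz}.

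\subsection{Structure of the paper}

Section \ref{sec:fill} introduces fillable surfaces. In Section \ref{sec:sw} we use Seiberg--Witten invariants to turn a fillable surface into an infinite family (Theorem \ref{thm:family}). We construct $Z$ in Section \ref{sec:Z} and study its fundamental group in Section \ref{sec:group}, where the key point is that one extra relation makes all meridians central (Proposition \ref{prop:collapse}). In Section \ref{sec:real} we double $Z$ and give a criterion for the fixed torus to be fillable. Section \ref{sec:ex} contains the two examples and the proofs of the theorems above.

\section{Fillable surfaces}\label{sec:fill}

All surfaces are closed, connected and smoothly embedded in oriented homotopy $4$-spheres, unless we say otherwise. Let $E(S)$ denote the exterior of $S$. Since $H_1(E(S);\Z)$ is $\Z$ or $\Z_2$, there is a unique connected double cover $\tE(S)$. Its boundary is a circle bundle over $S$. Each fibre is framed by the nearby fibres, and we call this the {\em fibre framing}. Recall that a compact symplectic $4$-manifold $(N,\omega)$ is a {\em weak filling} of a positive contact structure $\xi$ on $\partial N$ if $\omega|_\xi$ is nowhere zero.

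\begin{definition}\label{def:fill}
A surface $S$ is {\em fillable} if $\tE(S)$, with its given orientation, is a weak filling of a contact structure for which some fibre is Legendrian, with contact framing equal to the fibre framing.
\end{definition}

\begin{lemma}\label{lem:P}
One of the two standard projective planes in $S^4$ is fillable.
\end{lemma}
\begin{proof}
A standard projective plane has one minimum, one half-twisted band and one maximum. By \cite[\S 6.2]{gs}, its exterior is obtained from $S^1 \times D^3$ by attaching a $2$-handle along the closure of a $2$-braid with one crossing, with framing $0$ in dotted circle notation. Choose the plane for which the crossing is positive. A meridian is a third strand through the $1$-handle which crosses nothing, and its fibre framing is $0$. Draw these three strands as a front without cusps, as in \cite{gom2}. The Thurston--Bennequin numbers are the writhes, namely $1$ for the attaching circle and $0$ for the meridian. Hence the exterior is a Stein domain in which the meridian is Legendrian with the required framing. Now pass to the double cover.
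\end{proof}

We denote this projective plane by $P$.

\begin{lemma}\label{lem:sum}
If $S_1 \subset W_1$ and $S_2 \subset W_2$ are fillable, then so is $S_1 \# S_2 \subset W_1 \# W_2$.
\end{lemma}
\begin{proof}
Let $K_i \subset \partial \tE(S_i)$ be the Legendrian fibres. The manifold $\tE(S_1 \# S_2)$ is obtained by identifying fibred neighbourhoods of $K_1$ and $K_2$. Equivalently, we join the two manifolds by a $1$-handle and attach a $2$-handle along $K_1 \# K_2$, suitably oriented, with the sum of the fibre framings. The contact framing of a Legendrian connected sum exceeds the sum of the contact framings by one \cite{eh2}. So both handles are Weinstein handles, and attaching them preserves weak fillings \cite{eh1}. A Legendrian push-off of $K_1$, disjoint from the handles, is isotopic to a fibre of the new boundary and has the required framing.
\end{proof}

\begin{lemma}\label{lem:T3}
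Let $S$ be a torus, and identify $\partial \tE(S)$ with $\R^3/\Z^3$ so that the fibres are linear. Suppose that $\tE(S)$ has a symplectic form $\omega$, inducing its orientation, whose restriction to the boundary is constant and does not have the fibre direction in its kernel. Then $S$ is fillable.
\end{lemma}
\begin{proof}
Choose integral coordinates $(x,y,z)$ such that $\partial_x$ is the fibre direction and $\omega(\partial_x, \partial_y) \neq 0$. For one choice of sign, the kernel $\xi$ of
\[
dz + \epsilon \left( \cos (2\pi z) \, dx \pm \sin (2\pi z) \, dy \right)
\]
is a positive contact structure. For small $\epsilon > 0$ it is close to the span of $\partial_x$ and $\partial_y$, so $\omega|_\xi \neq 0$. The fibre $\{y = 0, \, z = 1/4\}$ is Legendrian and $\xi$ is constant along it.
\end{proof}

\section{Seiberg--Witten invariants and infinite families}\label{sec:sw}

For a closed oriented $4$-manifold $N$ with $b_+(N) > 1$, put
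\[
\mathcal{SW}_N = \sum_{\mathfrak{s}} SW(N,\mathfrak{s}) \, [c_1(\mathfrak{s})] \in \Z[ H^2(N;\Z)/\mathrm{torsion} ].
\]
We use the following known results.
\begin{itemize}
\item[(F1)]{Every weak filling embeds symplectically in a closed symplectic $4$-manifold with $b_+ > 1$ (\cite{eli,etn}; for the condition on $b_+$ see \cite[\S 4]{os}).}
\item[(F2)]{If $N$ is symplectic, then $\mathcal{SW}_N \neq 0$ \cite{tau1,tau2}.}
\item[(F3)]{Let $T^2 \times D^2 \subset N$, where the class $u$ of the torus has infinite order. Let $K \subset S^3$ be a knot with exterior $E(K)$. Form $N_K$ by replacing $T^2 \times D^2$ with $S^1 \times E(K)$, matching $\partial D^2$ with the longitude of $K$. Then $N_K$ has the homology and intersection form of $N$, and $\mathcal{SW}_{N_K} = \pm \Delta_K(u^2) \, \mathcal{SW}_N$. This is the knot surgery formula of \cite{fs2}. In this generality it follows from \cite{tau3,mt}.}
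\item[(F4)]{If $N$ contains an embedded sphere of square zero whose class has infinite order, then $\mathcal{SW}_N = 0$ \cite[Lemma 5.1]{fs0}.}
\end{itemize}

Let $S \subset W$ be a surface with cyclic knot group, and let $\gamma \subset S$ be a two-sided non-separating simple closed curve with annular neighbourhood $\mathcal{A}$. Trivialise the normal bundle of $S$ over $\mathcal{A}$ so that the push-off of $\gamma$ is trivial in the knot group. Given a knot $K$, let $\mathcal{A}' \subset \partial E(K)$ be a neighbourhood of a meridian. Remove $D^2 \times \mathcal{A}$ from $W$, remove $D^2 \times \mathcal{A}'$ from $\partial( D^2 \times E(K))$, and glue the boundaries by a product map. The surfaces $S \setminus \mathcal{A}$ and $\{0\} \times (\partial E(K) \setminus \mathcal{A}')$ join to form a surface $S(\gamma,K)$.

\begin{lemma}\label{lem:knot}
The ambient manifold of $S(\gamma,K)$ is diffeomorphic to $W$. The surfaces $S(\gamma,K)$ and $S$ are abstractly diffeomorphic and have the same normal Euler number and knot group.
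\end{lemma}
\begin{proof}
The complement of $D^2 \times \mathcal{A}'$ is the exterior of the spun knot of $K$. Since $\gamma$ is null-homotopic in $W$, the complement of $D^2 \times \mathcal{A}$ is $W \# (S^2 \times D^2)$. So the ambient manifold is the connected sum of $W$ with either $S^4$ or the Gluck twist of a spun knot, which is again $S^4$ \cite{glu}. We have replaced one framed annulus by another, so the abstract surface and its normal Euler number are unchanged. Finally,
\begin{equation}\label{eq:ext}
E(S(\gamma,K)) = E(S) \cup_{S^1 \times \mathcal{A}} \left( S^1 \times E(K) \right).
\end{equation}
The meridian of $K$ normally generates $\pi_1(E(K))$ and is identified with the push-off of $\gamma$. So the knot group is unchanged by van Kampen's theorem.
\end{proof}

\begin{theorem}\label{thm:family}
Suppose in addition that $S$ is fillable. Let $K_n$ be the connected sum of $n$ trefoils and let $S_n = S(\gamma,K_n)$. Then each $S_n$ is equivalent to only finitely many of the others, and no $S_n$ has an unknotted torus as a connected summand.
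\end{theorem}
\begin{proof}
The rim torus $S^1 \times \gamma$ is non-separating in $\partial E(S)$. The kernel of $H_2(\partial E(S);\Q) \to H_2(E(S);\Q)$ is zero if $S$ is non-orientable, and is spanned by a push-off of $S$ otherwise. A push-off meets a meridian once, whereas the rim torus misses one. So the rim torus has infinite order in $H_2(E(S))$, and its preimage has infinite order in $H_2(\tE(S))$. If $K$ is the unknot, then (\ref{eq:ext}) only adds a collar to $E(S)$. It follows that $\tE(S_n)$ is obtained from $\tE(S)$ by knot surgery along a parallel copy of this preimage.

Being a weak filling is an open condition on $\omega$. We may therefore assume that the periods of $\omega$ on a basis of $H_2(\tE(S);\Q)$ are linearly independent over $\Q$. Embed $\tE(S)$ in a closed symplectic manifold $N$ using (F1). Since $\omega$ extends, $H_2(\tE(S);\Q)$ injects into $H_2(N;\Q)$. Knot surgery gives closed manifolds $N_n \supset \tE(S_n)$ such that $H_2(\tE(S_n);\Q)$ injects into $H_2(N_n;\Q)$. By (F2) and (F3), $\mathcal{SW}_{N_n} \neq 0$.

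Fix $n$ and suppose that $S_k$ is equivalent to $S_n$. Then $\tE(S_k)$ embeds in $N_n$, injectively on rational $H_2$. Hence $N_n$ is obtained from some closed manifold by knot surgery with $K_k$, or its mirror image, along a torus whose class $u$ has infinite order. By (F3), $\mathcal{SW}_{N_n}$ is divisible by $(u^2 - 1 + u^{-2})^k$. The group ring is a unique factorisation domain, so $k$ is at most the number of irreducible factors of $\mathcal{SW}_{N_n}$.

The exterior of an unknotted torus is a plumbing of two spheres of square zero at two points. If $S_n$ had an unknotted torus summand, these spheres would have infinite order in $H_2(E(S_n))$. Lifting one of them to $\tE(S_n) \subset N_n$ would contradict (F4).
\end{proof}

\section{The manifold $Z$}\label{sec:Z}

Let $\zeta = e^{2\pi i/3}$, $\mathcal{O} = \Z[\zeta]$ and $\tau = (1-\zeta)/3$. Define a lattice in $\C^2$ and an affine map by
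\[
\Lambda = \{ (z,w) \in \mathcal{O}^2 \; | \; w - z \in 3\tau \mathcal{O} \}, \qquad t(z,w) = (\zeta z, w + \tau).
\]
Then $t$ induces an automorphism of order $3$ of $J = \C^2/\Lambda$, which acts freely because $\tau \notin \mathcal{O}$. The quotient $Y$ is a bielliptic surface with fundamental group $\Gamma = \langle \Lambda, t \rangle$. Let $c \in \Gamma$ be translation by $(1,1)$. The lattice $\Lambda$ is spanned by $t^j c t^{-j} = (\zeta^j, 1)$ and $t^3 = (0,3\tau)$, so $t$ and $c$ generate $\Gamma$. They act on $w$ by independent translations, so they form a basis of $H_1(Y;\Z) \cong \Z^2$.

Consider the elliptic curves $\widetilde{A} = \{z = 0\}$, $T_0 = \{w = z\}$ and $T_j = t^j T_0$ in $J$, where $j$ is taken mod $3$. Let $C = \C/3\tau\mathcal{O}$ and define
\[
p_j : J \to C, \qquad p_0(z,w) = w - z, \quad p_j = p_0 \circ t^{-j}.
\]
Then $T_j = p_j^{-1}(0)$, and $p_j$ maps each of the other three curves isomorphically onto $C$. In the coordinate $z$, the curve $T_0$ meets $\widetilde{A}$, $T_1$, $T_2$ at the distinct points
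\[
o = 0, \qquad n' = -\zeta/3, \qquad n'' = -1/3,
\]
and $t$ maps $n''$ to $n'$. So the image of the four curves in $Y$ is a nodal curve $D$ with two components. One is the embedded torus $A = \widetilde{A}/\langle t \rangle$. The other is the image of an immersion of $T = \C/\mathcal{O}$, which meets $A$ once, at $o$, and has one double point $n$, with preimages $n'$ and $n''$. Both normal bundles are trivial. For the flat K\"ahler form $\omega$, the area of $T$ is twice that of $A$.

Let $a \subset A$ be the simple closed geodesic given by $\{0\} \times [0,\tau]$. It represents $t$. Let $a_0$ be a parallel geodesic. Frame the normal bundle of $T$ arbitrarily, and frame that of $A$ so that the push-off of $a$ is the loop
\begin{equation}\label{eq:push}
x \mapsto (\epsilon e^{2\pi i x/3}, x\tau), \qquad 0 \le x \le 1.
\end{equation}
After a small isotopy of $D$ near $o$ and $n$, the branches meet $\omega$-orthogonally \cite[Lemma 2.3]{gom}. The symplectic neighbourhood theorem then gives a symplectic immersion of the product $D^2 \times (T \sqcup A)$ onto a neighbourhood of $D$, which induces these framings and exchanges the two factors at each double point. Use action-angle coordinates $(r,\theta)$ on the normal discs, and complete $Y \setminus D$ by adding the points with $r = 0$. The result is a compact symplectic manifold with corners, which we call $V$. It has two faces $S^1 \times T^\circ$ and $S^1 \times A^\circ$. Here $T^\circ$ has boundary circles at $o, n', n''$, and $A^\circ$ has one at $o$. Near each face, $\omega$ is the sum of $dr \wedge d\theta$ and an area form. There is one corner torus over each of $o$ and $n$.

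Let $\ell_0 \subset T$ be the straight segment from $o$ to $n'$. Choose a closed annulus $U \subset T \setminus \ell_0$ with the same area as $A$, whose core passes through $n''$ and represents $c$. Its boundary curves $c_1, c_2$ cut $T^\circ$ into a pair of pants $B$, with third boundary circle at $n''$, and a four-holed sphere $Q$. Choose an area preserving map $\phi : U \to A$ which sends both $c_1$ and $c_2$ onto $a_0$ and is a diffeomorphism from the interior of $U$ to $A \setminus a_0$. We require that $\phi$ takes the class $c$ to the class of $a$, sends $n''$ to $o$, and is the identity in the Darboux coordinates at these two points. It induces a map $\phi : B \to A^\circ$.

Let $G$ be the closed surface of genus $2$ obtained from $Q$ by two identifications. First identify $c_1$ with $c_2$ as $\phi$ does, and call the resulting curve $c$. Then identify the circles at $o$ and $n'$ by negating the angle, and call the resulting curve $\nu$. The arc $\ell_0$ closes up to a simple closed curve $\ell$ which crosses $\nu$ once and misses $c$. The surface $G$ inherits an area form $\omega_G$.

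\begin{definition}
Let $Z$ be obtained from $V \sqcup (S^1 \times G \times [0,1])$ by gluing $S^1 \times B$ to $S^1 \times A^\circ$ via $(\theta,x) \mapsto (-\theta, \phi(x))$, and gluing $S^1 \times Q$ to $S^1 \times G \times \{0\}$ via the quotient map $Q \to G$.
\end{definition}

We give the collar $S^1 \times G \times [0,1]$ the form $d\theta \wedge ds + \omega_G$, where $s \in [0,1]$. The tori over $c_1$, $c_2$, $a_0$ and $c$ become a single torus $R \subset Z$.

\begin{lemma}\label{lem:Z}
$Z$ is a compact oriented smooth $4$-manifold with $\partial Z = S^1 \times G$ and $\chi(Z) = 2$. The forms on the two pieces glue to a closed $2$-form $\omega_0$ which is symplectic on $Z \setminus R$. There is a neighbourhood $T^2 \times D^2$ of $R$, with coordinates $(\theta,\psi,v)$, on which
\[
\omega_0 = d \operatorname{Re}(v^2) \wedge d\theta + d \operatorname{Im}(v^2) \wedge d\psi.
\]
\end{lemma}
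\begin{proof}
Away from $R$ and the corners, the gluings are those of a symplectic sum. Near each corner, $V$ is the product of $T^2$ with a quadrant, in action-angle coordinates. The first gluing joins the two quadrants to form a half-plane, and the collar supplies the complementary half-plane along $S^1 \times \nu$. So $Z$ is smooth and symplectic there.

Near each of $c_1, a_0, c_2, c$, write the area form as $dp \wedge d\psi$, with $p=0$ on the curve, using coordinates compatible with the gluings. Negate $(r,\theta)$ near $A$, and put $r = -s$ in the collar. A neighbourhood of $R$ is then the product of $T^2$ with a union of four half-discs in the $(r,p)$-plane, on each of which the form is $dr \wedge d\theta + dp \wedge d\psi$. They are glued in the cyclic order $c_1, a_0, c_2, c$ and lie alternately in $\{r \ge 0\}$ and $\{r \le 0\}$. Their union is thus a double cover of a disc branched at the centre, and we take $v^2 = r + ip$. Lastly, $\chi(Z) = \chi(V) = \chi(Y) - \chi(D) = 2$.
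\end{proof}

We will need a second description of $Z$. Delete small balls around $o$ and $n$ from $Y$. Identify their boundaries by the map which, in Darboux coordinates, matches $A$ with the branch at $n''$ and conjugates the normal coordinate. This gives $\widehat{Y} \cong Y \# (S^1 \times S^3)$. The curve $D$ becomes an embedded orientable surface $\widehat{G} \subset \widehat{Y}$ of genus $3$ with a framed normal bundle. It is obtained from $T^\circ \sqcup A^\circ$ by joining the circle at $n'$ to the circle of $T^\circ$ at $o$, and the circle at $n''$ to $\partial A^\circ$. The curves $a_0, c_1, \ell$ lie on $\widehat{G}$, are disjoint, and have connected complement.

\begin{lemma}\label{lem:hat}
There is a diffeomorphism $Z \cong ( \widehat{Y} \setminus (D^2 \times \widehat{G}) ) \cup (S^1 \times M)$, where $M$ is obtained from $G \times [0,1]$ by attaching a $1$-handle and $\partial M = \widehat{G} \sqcup G$. The curves $a_0, c_1, \ell$ on $\widehat{G}$ are homotopic in $M$ to the curves $c, c, \ell$ on $G$.
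\end{lemma}
\begin{proof}
Write $r_T, r_A$ for the normal action coordinates of $T$ and $A$. Consider the union of the collar and the sets $\{r \le \epsilon\}$ over $Q$, $B$ and $A^\circ$, where over $B$ and $A^\circ$ we omit a collar of width $2\epsilon$ of the circles at $n''$ and $o$. The circle coordinates agree once that of $A$ is negated, so this union is a product $S^1 \times M$. Here $M$ is $G \times [0,1]$ with a thickened pair of pants attached along two parallel copies of $c$, which amounts to attaching a $1$-handle. The statement about the curves is clear from this description.

The rest of $Z$ consists of the copy $\{r \ge \epsilon\}$ of the exterior of $D$, together with the block $T^2 \times \{ |r_A| \le \epsilon, \; \epsilon \le r_T \le 2\epsilon \}$ in the half-plane formed by the two corners. This block is the product of an interval with the exterior of a Hopf link. It joins the exteriors of the links of $o$ and $n$ by $(\theta_T,\theta_A) \mapsto (\theta_T,-\theta_A)$. So the rest of $Z$ is the exterior of $\widehat{G}$.
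\end{proof}

\section{The fundamental group}\label{sec:group}

Base all loops on the corner torus over $o$, at the start of $\ell_0$. We regard $T^\circ$, $A^\circ$ and $G$ as the sections of the corresponding products through the base point. Let $\Pi = \pi_1(V)$ and let $\mu, \nu \in \Pi$ be the meridians of $T$ and $A$. Thus $\mu$ is the circle factor of $\partial Z$, and $\nu$ is represented by the curve of the same name on $G$. The quotient of $\Pi$ by the normal closure of $\mu$ and $\nu$ is $\Gamma$. Let $\Pi_0 \subset \Pi$ be the preimage of $\Lambda$, which is the fundamental group of the complement of the four curves in $J$. By a meridian of $T_j$ we mean any conjugate in $\Pi_0$ of a positively oriented one.

Close up the arc $a \subset A^\circ$ along $\partial A^\circ$ to obtain an element $a \in \Pi$. It maps to $t$ and commutes with $\nu$. Put
\[
\mu_j = a^j \mu a^{-j}, \qquad j \in \Z.
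\]
Then $\mu_j$ is a meridian of $T_j$.

\begin{lemma}\label{lem:nori}
The kernel of $p_{j*} : \Pi_0 \to \pi_1(C \setminus \{0\})$ commutes with every meridian of $T_j$. In particular, meridians of $T_i$ and $T_j$ commute if $i \not\equiv j \pmod 3$, and two meridians of $T_j$ with the same image under $p_{j*}$ are equal. Moreover, $\Pi$ is generated by the fundamental groups of the two faces.
\end{lemma}
\begin{proof}
On the complement of the four curves, $p_j$ is a smooth algebraic map onto $C \setminus \{0\}$ with connected fibres. By \cite[Lemma 1.5]{nori}, the kernel of $p_{j*}$ is the image of the fundamental group of a general fibre. The other three curves cross $T_j$ transversally at distinct points, so the map is a trivial bundle over a small punctured disc around $0$. Hence one meridian of $T_j$ commutes with the kernel. The kernel is normal, so all of them do.

Meridians of the other curves lie in the kernel. Suppose that two meridians $x$ and $yxy^{-1}$ of $T_j$ have the same image. The puncture loop generates its own centraliser in the free group $\pi_1(C \setminus \{0\})$. So $y$ is the product of a power of $x$ and an element of the kernel, and $yxy^{-1} = x$.

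Finally, the kernel of $p_{0*}$ comes from $T^\circ$, the curve $\widetilde{A}$ is a section of $p_0$, and $\Pi$ is generated by $\Pi_0$ and $a$.
\end{proof}

By van Kampen's theorem, $\pi_1(Z)$ is obtained from $\Pi$ by adjoining the loop $\ell$, subject to the relations which say that $\ell$ conjugates one copy of $\pi_1(S^1 \times B)$ to the other. The first copy is generated by $\mu, \nu, a$, and the second is based along $\ell_0$. Explicitly,
\begin{equation}\label{eq:hnn}
\ell \mu \ell^{-1} = \mu, \qquad \ell \nu \ell^{-1} = (\mu')^{-1}, \qquad \ell a \ell^{-1} = c'.
\end{equation}
Here $\mu'$ is the meridian of $T_1$ based along $\ell_0$. The loop $c'$ follows $\ell_0$ to the node, passes to the other branch, follows $\phi^{-1}(a)$ and returns. Its image in $\Gamma$ is $tct^{-1} = (\zeta,1)$.

\begin{lemma}\label{lem:rel}
In $\pi_1(Z)$, the elements $\nu$ and $\mu_j$, $j \in \Z$, commute with one another, and
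\[
\ell \nu \ell^{-1} = \mu_1^{-1}, \qquad \ell \mu_j \ell^{-1} = \mu_{3j} \quad (j \ge 0).
\]
Every element of $\pi_1(Q)$ commutes with $\ell^j \nu \ell^{-j}$ for all $j \ge 2$.
\end{lemma}
\begin{proof}
The meridians $\mu'$ and $\mu_1$ are based along straight segments in $\C^2$ from the origin to the line $t\{w=z\}$. Since $p_1$ is affine, the two segments have the same image. So $\mu' = \mu_1$ by Lemma \ref{lem:nori}.

Next compare $p_{0*}(a^3)$ with $p_{0*}(c')$. As $p_0$ maps $\widetilde{A}$ and $T_1$ isomorphically to $C$, each is represented by a simple arc from the puncture to itself, closed up near the puncture. The two arcs have the same homology class, because $p_0(0,3\tau) = 1 - \zeta = p_0(\zeta,1)$. They are therefore isotopic, and $p_{0*}(c') = p_{0*}(\mu^k a^3 \mu^{k'})$ for some integers $k,k'$. By Lemma \ref{lem:nori}, $c'$ and $\mu^k a^3 \mu^{k'}$ act in the same way on the meridians of $T_0$.

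We prove by induction on $j \ge 0$ that $\ell \mu_j \ell^{-1} = \mu_{3j}$ and that this element commutes with $\mu$. The case $j = 0$ is in (\ref{eq:hnn}). For $j > 0$, the inductive hypothesis gives
\[
\ell \mu_j \ell^{-1} = c' \mu_{3j-3} (c')^{-1} = \mu^k \mu_{3j} \mu^{-k}.
\]
Now $\mu_j$ commutes with $\mu$, by Lemma \ref{lem:nori} if $3 \nmid j$ and by induction if $3 \mid j$. Since $\ell$ commutes with $\mu$, so does $\ell \mu_j \ell^{-1}$, which is therefore equal to $\mu_{3j}$. This completes the induction.

Conjugating by powers of $a$ shows that all the $\mu_j$ commute with one another, and they commute with $\nu$ because $a$ and $\mu$ do. For $j \ge 2$, the element $\ell^j \nu^{-1} \ell^{-j} = \mu_{3^{j-1}}$ is a meridian of $T_0$. The map $p_{0*}$ sends $\pi_1(Q)$ into the subgroup generated by $p_{0*}(\mu)$, so the last statement follows from Lemma \ref{lem:nori}.
\end{proof}

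\begin{proposition}\label{prop:collapse}
Let $\pi$ be a quotient of $\pi_1(Z)$ in which, for some $k \ge 1$,
\begin{equation}\label{eq:extra}
\ell^{2k} \nu \ell^{-2k} = (\ell^k \nu \ell^{-k})^2 \nu^{-1}.
\end{equation}
Then $\mu = \nu^{-1}$ and this element is central in $\pi$. Thus $\pi/\langle \mu \rangle$ is generated by $\ell$ and a quotient of $\Gamma$. If $\ell$ commutes with $c$ in $\pi/\langle \mu \rangle$, then this group is generated by $\ell$ and $c$.
\end{proposition}
\begin{proof}
Write the abelian subgroup generated by $\nu$ and the $\mu_j$ additively, and put $y_j = \mu_j + \nu$. Conjugation by $a$ sends $y_j$ to $y_{j+1}$. For $j \ge 0$, conjugation by $\ell$ sends $y_j$ to $y_{3j} - y_1$. Relation (\ref{eq:extra}) reads $y_{3^{2k-1}} = 2 y_{3^{k-1}}$. So with $q = 3^{2k-1} - 3^{k-1}$ we have
\[
y_{j+q} = 2y_j \quad \text{and} \quad y_{j+3q} = 8y_j \qquad \text{for all } j.
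\]
Conjugating the first equation by $\ell$ gives $8y_{3j} - y_1 = 2y_{3j} - 2y_1$ for $j \ge 0$. Conjugating this by $a^i$, we obtain
\[
y_{i+1} = -6 y_{i+3j} \qquad \text{for all } i \text{ and all } j \ge 0.
\]
Hence $y_{i+1} = -6y_{i+3} = y_{i+4}$, and the sequence has period $3$. It follows that $y_i = y_{i+3q} = 8y_i$, so $7y_i = 0$ and $y_{i+1} = -6y_i = y_i$. The sequence is thus constant, and $y_i = y_{i+q} = 2y_i$ gives $y_i = 0$.

We have shown that $\mu = \nu^{-1}$. This element is the circle factor of both faces, up to sign, and commutes with $\ell$. So it is central by Lemma \ref{lem:nori}.

In $\pi/\langle \mu \rangle$ we have $\ell t \ell^{-1} = tct^{-1}$, and the right hand side commutes with $c$ because it comes from $\Lambda$. If $\ell$ commutes with $c$, it follows that $t$ does too. Then $\ell t \ell^{-1} = c$, and so $t = c$.
\end{proof}

Let $G' \subset G$ be a regular neighbourhood of $\nu \cup \ell$ and let $G''$ be the closure of its complement. These are one-holed tori, and $c \subset G''$.

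\begin{lemma}\label{lem:H1}
$H_1(Z;\Z)$ is freely generated by $c$ and $\ell$, and $\mu$ is null-homologous. There is a simple closed curve $d \subset G''$, crossing $c$ once, such that $\nu$ and $d$ span the kernel of $H_1(G;\Z) \to H_1(Z;\Z)$.
\end{lemma}
\begin{proof}
The surfaces $A^\circ$ and $T^\circ$ show that $\mu$ and $\nu + 2\mu$ vanish in $H_1(V)$, so $H_1(V) = H_1(Y)$. The relations (\ref{eq:hnn}) then reduce to $t = c$. The coefficient of $\ell$ is given by intersection with the hypersurface $(S^1 \times A^\circ) \cup (S^1 \times \nu \times [0,1])$, which misses $G'' \subset \partial Z$. So a curve in $G''$ crossing $c$ once is homologous in $Z$ to a multiple of $c$, and we obtain $d$ from it by Dehn twists along $c$.
\end{proof}

\section{Real structures on the double of $Z$}\label{sec:real}

Let $\rho$ be an orientation reversing involution of $G$ whose fixed set is a single circle $\delta$. After conjugating $\rho$ by a diffeomorphism isotopic to the identity, we may assume that $\rho^* \omega_G = -\omega_G$. Define
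\[
X_\rho = Z \cup_{\mathrm{id} \times \rho} Z.
\]
Exchanging the two copies of $Z$ is a Real structure $\sigma$ on $X_\rho$, with fixed torus $S_\rho = S^1 \times \delta$. The quotient is
\[
W_\rho \cong Z \cup (S^1 \times H_\rho), \qquad H_\rho = (G \times [-1,1]) / (x,s) \sim (\rho(x),-s).
\]
Here $H_\rho$ is a handlebody, being an interval bundle over the surface with boundary $G/\rho$. Let $E_\rho$ be the exterior of $S_\rho$ in $W_\rho$. It has Euler characteristic $2$. We orient it using $\omega_0$.

\begin{proposition}\label{prop:fill}
Suppose that $H_1(E_\rho;\Z) \cong \Z$ and that the curves $c, \delta \subset G \subset \partial Z$ are non-zero in this group. If a homotopy $4$-sphere is obtained by gluing $T^2 \times D^2$ to $E_\rho$, then the core torus is fillable.
\end{proposition}
\begin{proof}
Let $\lk$ be a generator of $H^1(E_\rho;\Z)$. Consider the class $[d\theta] \cup \lk$ on $S^1 \times (H_\rho \setminus \delta)$. By Poincar\'e duality, its restriction to $\partial Z$ extends over $Z$ provided that it pairs trivially with every $\alpha \in H^1(Z;\R)$. By Lemma \ref{lem:H1}, both $\lk$ and $\alpha$ vanish on $\mu$, $\nu$ and $d$. Since $\nu$ and $d$ span a Lagrangian subspace of $H_1(G;\R)$, we have $\lk \cup \alpha = 0$ on $\partial Z$. So the class extends to $H^2(E_\rho;\R)$. It is non-zero on $R$, which is homologous to $S^1 \times c$, and on the push-off $S^1 \times \delta$ of $S_\rho$. It is also non-zero on the torus in $\partial E_\rho$ spanned by $\mu$ and the new meridian, since that meridian generates $H_1(E_\rho;\Z)$.

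The double cover $\tE$ of $E_\rho$ is the exterior of $S_\rho$ in $X_\rho$. Let $\eta$ be a closed $2$-form representing the pullback of our class. We may take $\eta$ to be $T^2$-invariant near the two copies of $R$, and to be a constant form on $T^3$ throughout a collar of $\partial \tE$.

The forms $\omega_0$ and $-\omega_0$ on the two copies of $Z$ glue to a closed form on $X_\rho$, which we also denote by $\omega_0$. The torus $S_\rho$ is Lagrangian, and near it $\omega_0 = dx_1 \wedge d\theta + dx_2 \wedge d\psi$, where $\psi$ is the angle along $\delta$ and $x = (x_1,x_2)$ is a normal coordinate. In the collar of $\partial \tE$, replace $x$ by $\kappa(|x|) x/|x|$ in this formula. Here $\kappa$ is non-decreasing, vanishes near $\partial \tE$, and equals $|x|$ near the inner end of the collar.

The modified form $\omega_0$ is closed, vanishes near $\partial \tE$ and satisfies $\omega_0^2 \ge 0$. Its degeneracy locus is a compact subset of three disjoint open sets $T^2 \times F_i$, where $F_1, F_2$ are discs and $F_3$ is an annulus. On each of these, $\omega_0 = df_1 \wedge d\theta + df_2 \wedge d\psi$ for functions $f_1,f_2$ on $F_i$, and $\eta$ is an area form on every fibre $T^2$. Choose compactly supported $2$-forms on the $F_i$ such that the sum $\beta$ of their pullbacks satisfies $\eta \wedge \beta > 0$ on the degeneracy locus. After multiplying $\beta$ by a large constant, we have $\eta \wedge (\omega_0 + \beta) > 0$ there. Since $\omega_0 \wedge \beta = \beta^2 = 0$,
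\[
(\omega_0 + \beta + \epsilon \eta)^2 = \omega_0^2 + 2\epsilon \, \eta \wedge (\omega_0 + \beta) + \epsilon^2 \eta^2.
\]
By compactness, this is positive everywhere for small $\epsilon > 0$. The resulting symplectic form restricts to the constant form $\epsilon \eta$ on $\partial \tE$. By the first paragraph, its kernel does not contain the lifted meridian. So Lemma \ref{lem:T3} applies.
\end{proof}

\section{Examples}\label{sec:ex}

We now choose two involutions $\rho$. For the first, remove from $\R^2/\Z^2$ a small disc centred at $(1/4,1/4)$, and let $\rho_0(x,y) = (y,x)$. The involution $\rho_0$ fixes a single arc, and it reflects the antidiagonal circle, which crosses this arc twice in the same direction. Identify both $G'$ and $G''$ with this model by orientation preserving diffeomorphisms, so that the horizontal circles are isotopic to $\nu$ and $d$, and the antidiagonals to $\ell$ and $c$. The two involutions glue to an involution $\rho_1$ of $G$ with one fixed circle $\delta$. The curves $\ell$ and $c$ bound discs in $H_{\rho_1}$.

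\begin{proposition}\label{prop:S4}
$W_{\rho_1}$ is diffeomorphic to $S^4$.
\end{proposition}
\begin{proof}
We use a standard observation. Let $F$ be a framed surface in a $4$-manifold $N$ and let $H$ be a handlebody with boundary $F$. Then $(N \setminus (D^2 \times F)) \cup (S^1 \times H)$ is obtained from $N$ by surgery on a complete system of meridians of $H$, which turns $F$ into a sphere, followed by surgery on that sphere. Indeed, these surgeries are the handles of the cobordism $(N \times [0,1]) \cup (D^2 \times H)$.

By Lemma \ref{lem:hat}, this applies to $W_{\rho_1}$ with $N = \widehat{Y}$, $F = \widehat{G}$ and $H = M \cup H_{\rho_1}$. The meridians are $a_0, c_1, \ell$. Let $\Theta$ be a push-off of $A$ in its framing. We choose it to miss the two deleted balls and the curve $\ell$. Then $\Theta$ meets $\widehat{G}$ transversally in one point, near $o$. Performing the surgery on $a_0$ in a neighbourhood which contains an annulus of $\Theta$, we see that it also turns $\Theta$ into a framed sphere. So after the three surgeries we have two framed spheres which meet once. A neighbourhood of their union is a punctured $S^2 \times S^2$, and therefore surgery on either sphere gives the same manifold.

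Apply the observation again, now to $\Theta$. We find that $W_{\rho_1}$ is obtained from $Y_0 \# (S^1 \times S^3)$ by surgery on $c_1$ and $\ell$, where $Y_0$ is the result of the torus surgery on $A \subset Y$ whose new meridian is the loop (\ref{eq:push}). The loop $\ell$ crosses the non-separating $3$-sphere once and $c_1$ misses it. So surgery on $\ell$ cancels the summand $S^1 \times S^3$.

Translations in $w$ give an action of the torus $C$ on $Y$. The orbit space is the sphere $\C/(\mathcal{O} \rtimes \Z_3)$, and there are three exceptional orbits, one of which is $A$. The loop (\ref{eq:push}) is a section of the action on the boundary of a neighbourhood of $A$. Hence the action extends freely over the new $T^2 \times D^2$, and $Y_0$ has only two exceptional orbits. Thus $Y_0$ is a union of two copies of $T^2 \times D^2$, and so is the product of $S^1$ with a $3$-manifold of Heegaard genus at most one. The meridian of $A$ is null-homologous in $Y \setminus A$, so $H_1(Y_0) = H_1(Y)/\langle t \rangle$ is infinite cyclic, generated by $c_1$. Therefore $Y_0 \cong S^1 \times S^3$, and surgery on $c_1$ gives $S^4$.
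\end{proof}

\begin{proposition}\label{prop:sc}
$X_{\rho_1}$ is simply-connected and $S_{\rho_1} \subset S^4$ is fillable.
\end{proposition}
\begin{proof}
The pair of pants $G' \setminus \nu$ has abelian image in the fundamental group of the first copy of $Z$, by Lemma \ref{lem:rel}. Likewise $G' \setminus \rho_1(\nu)$ has abelian image in that of the second. The curves $\nu$ and $\rho_1(\nu)$ cross once, so they give a basis $x,y$ of $\pi_1(G')$. In $\pi_1(X_{\rho_1})$, the element $x$ commutes with $yxy^{-1}$ and $y$ commutes with $xyx^{-1}$. Hence $[x,y]$ commutes with both, and all commutators are central in the image of $\pi_1(G')$. In particular $\ell$ commutes with $\ell \nu \ell^{-1} \nu^{-1}$, which is (\ref{eq:extra}) with $k=1$.

By symmetry, Proposition \ref{prop:collapse} applies to both copies of $Z$. So $\mu$ is central in $\pi_1(X_{\rho_1})$, and $x$ and $y$ are powers of $\mu$. Then so is $\ell$. Modulo $\mu$, the image of each copy of $\pi_1(Z)$ is therefore cyclic, and is equal to the image of $\pi_1(G)$. It follows that $\pi_1(X_{\rho_1})$ is a central extension of a cyclic group, and hence is abelian. By Lemma \ref{lem:H1}, it is the quotient of $H_1(G;\Z)$ by $\nu, d, \rho_1(\nu), \rho_1(d)$. These classes form a basis, so the group is trivial.

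It remains to check the hypotheses of Proposition \ref{prop:fill}. Here $\lk$ is the linking number with $S_{\rho_1}$ in $S^4$. If a curve $\gamma \subset G$ bounds a disc in $H_{\rho_1}$, then $\lk(\gamma) = \delta \cdot \gamma$, up to a sign independent of $\gamma$. In each of the two model tori, let $e_1,e_2$ be the coordinate classes, negated if necessary so that the component of $\delta$ is $e_1 + e_2$. Then $\lk(e_1) = 0$ by Lemma \ref{lem:H1}, and $\lk(e_2 - e_1) = \pm 2$ with the same sign in both tori. Hence $\lk(c) = \pm 2$ and $\lk(\delta) = \pm 4$.
\end{proof}

The second involution will have $c$ itself as its fixed circle. Choose loops $b_1, b_2 \in \pi_1(Q)$ around the two boundary curves of $U$ such that $b_1 \nu b_2 \mu' = 1$, and put $b = b_2 \mu'$. The image of $b$ in $\Gamma$ is $c^{\pm 1}$. The group $\pi_1(G \setminus c)$ is free on $\nu, \ell, b$, and its two boundary loops are $\nu b$ and $b \ell \nu \ell^{-1}$. Map it to the free group on $\nu, \lambda$ by
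\begin{equation}\label{eq:fold}
\nu \mapsto \nu, \qquad \ell \mapsto \lambda^2, \qquad b \mapsto \lambda^{-1} \nu \lambda^{-3}.
\end{equation}
This is an isomorphism onto the subgroup of words of even degree in $\lambda$. The boundary loops map to $(\nu\lambda^{-1})^2 \lambda^{-2}$ and its conjugate by $\lambda^{-1}$, and this is the boundary word of a one-holed Klein bottle. An isomorphism of surface groups which preserves the boundary loops is induced by a diffeomorphism. So (\ref{eq:fold}) exhibits $G$, cut along $c$, as the orientation double cover of a one-holed Klein bottle. The covering involution exchanges the two boundary circles and reverses their boundary orientations. After a conjugation supported near one of them, it agrees there with the identification defining $G$. We obtain an orientation reversing involution $\rho_2$ of $G$ with fixed set $\delta = c$.

\begin{proposition}\label{prop:cyclic}
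$\pi_1(E_{\rho_2})$ is infinite cyclic, generated by $\lambda$, and $c = \lambda^{\pm 4}$.
\end{proposition}
\begin{proof}
By van Kampen's theorem, $\pi_1(E_{\rho_2})$ is obtained from $\pi_1(Z)$ by adjoining an element $\lambda$ which commutes with $\mu$, subject to the identifications (\ref{eq:fold}). Put $\nu_i = \lambda^i \nu \lambda^{-i}$, so that $\nu_{2j} = \ell^j \nu \ell^{-j}$ and $b = \nu_{-1} \lambda^{-4}$. By Lemma \ref{lem:rel}, the elements $\nu_{2j}$ with $j \ge 0$ commute with one another, and $b$ commutes with $\nu_{2j}$ for $j \ge 2$. The latter says that $\nu_{-1} \nu_{2j-4} \nu_{-1}^{-1} = \nu_{2j}$. Conjugating by powers of $\lambda$, we find that for all $i < j$,
\[
\nu_i \nu_j \nu_i^{-1} = \begin{cases} \nu_j & \text{if } j - i \text{ is even}, \\ \nu_{j+4} & \text{if } j-i \text{ is odd}. \end{cases}
\]
Conjugating the relation $\nu_1 \nu_2 \nu_1^{-1} = \nu_6$ by $\nu_0$ gives $\nu_5 \nu_2 \nu_5^{-1} = \nu_6$. We also have $\nu_2 \nu_5 \nu_2^{-1} = \nu_9$. Hence
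\[
\nu_6 \nu_2^{-1} = \nu_5 \nu_2 \nu_5^{-1} \nu_2^{-1} = \nu_5 \nu_9^{-1}.
\]
The right hand side commutes with $\nu_1$, so $\nu_{10} \nu_6^{-1} = \nu_6 \nu_2^{-1}$. Shifting indices, $\nu_8 = \nu_4^2 \nu_0^{-1}$. This is (\ref{eq:extra}) with $k = 2$.

By Proposition \ref{prop:collapse}, $\mu = \nu^{-1}$ is central. Modulo $\mu$, we have $c^{\pm 1} = b = \lambda^{-4}$, which commutes with $\ell = \lambda^2$. By the same proposition, the quotient by $\mu$ is generated by $\lambda$. So $\pi_1(E_{\rho_2})$ is abelian. By Lemma \ref{lem:H1} it is the abelian group on $c, \ell, \lambda$ with relations $\ell = 2\lambda$ and $c = \pm 4\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
Part (1) is given by Propositions \ref{prop:S4} and \ref{prop:sc}. For (2), note that the meridian $m$ of $S_{\rho_2}$ is an odd power of $\lambda$, since it does not lift to a loop in $X_{\rho_2}$. The push-off of $\delta$ is $\lambda^{\pm 4}$. So for some integer $j$, the curve $m\delta^j \subset \partial E_{\rho_2}$ represents $\lambda^{\pm 1}$. Let $W$ be obtained by gluing $T^2 \times D^2$ to $E_{\rho_2}$ with this curve as meridian. Then $W$ is simply-connected and $\chi(W) = 2$, so $W$ is a homotopy sphere. The core torus has knot group $\Z$, and it is fillable by Proposition \ref{prop:fill}.
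\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonor}]
The case $h=1$ is \cite[Theorem 1.1]{mi}, so assume $h \ge 2$. Write $|e| = 2k$ and $h = 2g+k$, where $k \ge 1$ and $g \ge 0$. Let $S \subset S^4$ be the connected sum of $g$ copies of $S_{\rho_1}$ and $k$ copies of $P$. It has genus $h$ and normal Euler number $\pm e$. By taking mirror images it suffices to treat this sign.

The knot group of $S$ is the amalgam of the knot groups of the summands along a meridian $m$, and $m^2 = 1$ because $k \ge 1$. The quotient of $\pi_1(E_{\rho_1})$ by the normal closure of $m^2$ contains $\pi_1(X_{\rho_1}) = 1$ with index $2$. So $S$ has knot group $\Z_2$. It is fillable by Lemmas \ref{lem:P} and \ref{lem:sum}. As $h \ge 2$, it contains a two-sided non-separating curve $\gamma$. Lemma \ref{lem:knot} and Theorem \ref{thm:family} give infinitely many pairwise inequivalent surfaces $S_n \subset S^4$ with the same $h$ and $e$ and with knot group $\Z_2$.

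Conway--Orson--Powell \cite{cop} prove that a surface in $S^4$ with knot group $\Z_2$ is topologically isotopic to $U_{h,e}$ if $|e| < 2h$ or $h \le 3$. This finishes the proof if $g \ge 1$. If $g = 0$, choose $\gamma$ in a summand $P \# P$. Then $S_n = (P \# P)(\gamma,K_n) \# (h-2)P$, and we apply their theorem to the first summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:or}]
Let $S \subset \# g W$ be the connected sum of $g$ copies of the torus from Theorem \ref{thm:tori}(2). It has knot group $\Z$ and is fillable by Lemma \ref{lem:sum}. Lemma \ref{lem:knot} and Theorem \ref{thm:family} give infinitely many pairwise inequivalent surfaces of genus $g$ in $\# g W$ with knot group $\Z$. None has an unknotted torus summand, so none bounds a smoothly embedded handlebody. Finally, $\# g W$ is homeomorphic to $S^4$ \cite{fre}, and an orientable surface in $S^4$ with knot group $\Z$ and genus at least $3$ is topologically unknotted by \cite[Theorem 1.1]{cp}.
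\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:S4} requires $c$ to bound a disc in $H_\rho$. The proof of Proposition \ref{prop:cyclic} requires $c$ to be the fixed circle, in which case it bounds no such disc. This is why our method does not identify $W$.
\end{remark}

\end{document}
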